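# The sharp Sobolev threshold in the Newlander–Nirenberg theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$, $\frac12\le s\le1$ and $sp\ge1$. We prove that the Newlander–Nirenberg theorem holds for continuous almost complex structures of class $H^{s,p}$ in real dimension $2n$ if and only if $sp>1$. The best previous result, due to Hill and Taylor, requires $sp>2n$. In particular, the theorem holds for continuous $W^{1,p}$ structures for every $p>1$ and fails for $p=1$. We also prove a measurable Riemann mapping theorem in $\mathbb C^n$ for small Beltrami coefficients.

## 1. Introduction

Let $J$ be an almost complex structure on a smooth manifold of dimension $2n$. Its Nijenhuis tensor is
$$N_J(X,Y)=[JX,JY]-[X,Y]-J[JX,Y]-J[X,JY].$$
Call $f\in W^{1,2}_{\rm loc}$ *$J$-holomorphic* if $df\circ J=i\,df$ a.e. The Newlander–Nirenberg theorem [NN] says that a smooth $J$ with $N_J=0$ has $J$-holomorphic coordinates. For $n=1$, bounded measurable $J$ suffices (see [AIM]). We determine how much Sobolev regularity is needed when $n\ge2$, which we assume from now on.

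### Previous results

Nijenhuis and Woolf [NW], Malgrange [M] and Webster [W] proved the theorem for $J\in C^{1,\alpha}$. Hill and Taylor [HT] proved it for
$$J\in C^a\cap H^{s,p},\qquad 0<a<s,\quad a+s>1,\quad sp>2n,$$
where $H^{s,p}$ is the Bessel potential space. This includes $C^a$ for $a>\frac12$.

To my knowledge this is the weakest hypothesis known. Later work [Str, Y, GG, Sh] treats sharp regularity of the coordinates, parameters and boundaries, without lowering it. The critical and subcritical range $sp\le2n$ was left open, even for continuous structures in $W^{1,2n}$.

In that range the coordinates can only be expected to be homeomorphisms. For example, near $0$ the map $(z_1(1-\log|z_1|),z_2)$ is a chart for a continuous $W^{1,2}$ structure. It is not Lipschitz, not quasiconformal, and not in $W^{2,2}$.

### New results

The tensor $N_J$ is a sum of terms $J\nabla J$. For bounded $J$ these are defined by duality if $J\in H^{1/2,2}_{\rm loc}$, and pointwise if $J\in W^{1,1}_{\rm loc}$. We put $H^{1,1}=W^{1,1}$. By [RS, Theorem 2.2.5],
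$$H^{s,p}\cap L^\infty\subset H^{1/2,\,2sp}\qquad(\tfrac12\le s\le1,\ 1<p<\infty).\tag{1.1}$$
Thus $N_J$ is defined whenever $\frac12\le s\le1$ and $sp\ge1$. Theorems A and B settle this whole range.

**Theorem A.** *Let $\frac12\le s\le1$ and $1<sp<\infty$. Let $J$ be continuous and of class $H^{s,p}_{\rm loc}$, with $N_J=0$. Then the manifold has a complex atlas whose holomorphic functions are exactly the $J$-holomorphic functions.*

*The charts are homeomorphisms in $W^{1,t}_{\rm loc}\cap H^{1+s,q}_{\rm loc}$ for all $t<\infty$ and $1<q<p$. Their differentials are invertible a.e., and their inverses are locally Hölder with every exponent less than $1$.*

**Theorem B.** *There is a continuous almost complex structure $J$ on $\mathbb C^n$, with $N_J=0$, that lies in $H^{s,1/s}_{\rm loc}$ for every $s\in[\frac12,1]$ and has the following property. It is smooth off $\Sigma=E\times\mathbb C^{n-1}$, where $E$ is a Cantor set. Every function that is continuous near a point of $\Sigma$ and $J$-holomorphic off $\Sigma$ is independent of $z_1$ near that point. In particular, there is no chart at any point of $\Sigma$.*

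Theorem A follows from a result that needs no continuity. A structure near the standard one on an open set $U\subset\mathbb C^n$ has its $(0,1)$-vectors spanned by
$$L_j=\bar\partial_j-\sum_l\mu_{jl}\partial_l,\qquad j=1,\dots,n.$$
The matrices $\mu$ and $J$ are smooth functions of each other. Write $Lf=\bar\partial f-\mu\,\partial f$, and let $|\mu|$ be the operator norm. Then
$$[L_i,L_j]=\sum_lN_{ij}^l(\mu)\,\partial_l,\qquad N^l_{ij}(\mu)=L_j\mu_{il}-L_i\mu_{jl}.$$
For measurable $\mu$ with $|\mu|\le k$ we use the following integrability condition.

> $(I_r)$ On each $V\Subset U$ there are smooth $\mu_\nu$ with $|\mu_\nu|\le k$, $\mu_\nu\to\mu$ a.e., and $N(\mu_\nu)\to0$ in $L^r(V)$.

**Theorem C.** *There are $c_n,C_n>0$ such that (a) and (b) hold whenever $1<r\le2$, $|\mu|\le k$ and $0<k\le c_n(r-1)$.*

*(a) Suppose that $\mu$ satisfies $(I_r)$. This is the case if $\mu\in H^{s,p}_{\rm loc}$, $\frac12\le s\le1$, $r\le sp<\infty$ and $N(\mu)=0$. Then on every cube $Q$ with $4Q\subset U$ there is $F\in W^{1,4n}(Q;\mathbb C^n)$ with*
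$$LF=0,\qquad |F-\mathrm{id}|\le C_nk\operatorname{diam}Q.$$
*The map $F$ is a homeomorphism onto an open set, and $DF$ is invertible a.e. On any open subset of $Q$, the $W^{1,2}_{\rm loc}$ solutions of $Lu=0$ are exactly the functions $\Phi\circ F$ with $\Phi$ holomorphic.*

*(b) Conversely, if such an $F$ exists on $Q$, then on $\frac12Q$ the matrix $\mu$ is the a.e. limit of smooth $\mu_\nu$ with $|\mu_\nu|\le C(n)k$ and $N(\mu_\nu)=0$.*

*(c) The bound on $k$ has the optimal order. For all $r>1$ close to $1$ there is $\mu\in W^{1,r}_{\rm loc}$, with $|\mu|\le C_n(r-1)$ and $N(\mu)=0$, that has no chart at some point.*

**Corollary D.** *Let $J$ be a locally uniform limit of smooth structures $J_\nu$ with $N_{J_\nu}\to0$ in $L^r_{\rm loc}$ for some $r>1$. Then the conclusions of Theorem A hold, apart from the $H^{1+s,q}$ regularity. In particular, every $C^0$ limit of complex structures has a complex atlas.*

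### Method

The starting point is Prats's treatment of planar Beltrami equations with subcritical Sobolev coefficients [P]. He mollifies the coefficient and differentiates the equation. He bounds the resulting commutator using a fractional Leibniz estimate and the higher integrability of the solution. He then inverts the Beltrami operator at a *lower* integrability exponent, so that no smoothness is lost.

In Section 3 we apply this scheme to the defect $Lg$ of an approximate solution $g$. Differentiating the defect produces $N(\mu_\nu)\partial g$. Here $N(\mu_\nu)$ is a commutator with half a derivative on each factor, and it tends to zero in $L^{sp}$. Since $\partial g\in L^\ell$ for large $\ell$, we can invert at the exponent $q$ given by $\frac1q=\frac1{sp}+\frac1\ell$. One can arrange $q>1$ exactly when $sp>1$.

This reduces the defect by a factor $Ck$, but on a cube of half the size. In Section 4 we show that approximate charts on small cubes can be glued into one on a large cube, at the cost of a fixed factor. The worst defect $\mathcal E$ over all cubes therefore satisfies $\mathcal E\le Ck\,\mathcal E$, and so it vanishes. This last step is in the spirit of Simon's absorption argument [Si].

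## 2. Notation and linear estimates

Put $m=2n$ and $P=2m$, so that $W^{1,P}\subset C^{1/2}$. A *box* $R$ is a product of $m$ bounded open intervals. The box $R_\delta$ is obtained by shortening each interval by $\delta$ at both ends. We always take $\delta\in(0,1)$ small enough that the boxes considered are nonempty. Put $Q(x,\rho)=x+(-\rho,\rho)^m$ and $Q_\rho=Q(0,\rho)$.

Throughout, $|\mu|\le k$. Unless stated otherwise, the constants $C,c$ and the meaning of "small" depend only on $n$, the boxes and $\delta$.

We identify $\mathbb C^n$-valued functions $\omega$ with $(0,1)$-forms and write $\operatorname{div}\omega=\sum_j\partial_j\omega_j$. Let $\Gamma$ be the fundamental solution of $\Delta$, and put
$$Th=4\,\Gamma*\operatorname{div}h,\qquad S=\partial T.$$
Then $\operatorname{div}(h-\bar\partial Th)=0$. The operator $S$ is the analogue of the Beurling transform. It is a matrix of second-order Riesz transforms. These have norm at most $Ct^*$ on $L^t$, where $t^*=\max(t,\frac t{t-1})$; see [S2].

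Call $t\in(1,\infty)$ *admissible* if $kt^*\le c_0$, where $c_0=c_0(n)$ is small. Then $I-\mu S$ has an inverse of norm at most $2$ on $L^t$, given by a Neumann series. We always assume that $P$ is admissible. Finally, define
$$\mathcal D\omega=\big((L_i\omega_j-L_j\omega_i)_{i,j},\ \operatorname{div}\omega\big).$$

**Lemma 2.1.** *Let $\mathcal L$ be $L$ or $\mathcal D$, and let $q\le t$ be admissible. If $u\in W^{1,q}_{\rm loc}(R)$ and $\mathcal Lu\in L^t_{\rm loc}$, then $u\in W^{1,t}_{\rm loc}$ and*
$$\|\nabla u\|_{L^t(R_\delta)}\le C_t\big(\|\mathcal Lu\|_{L^t(R)}+\|u\|_{L^t(R)}\big).$$

*Proof.* Let $\mathcal L_0$ be the operator with $\mu=0$. We have
$$\tfrac14\Delta g=\operatorname{div}\bar\partial g,\qquad \tfrac14\Delta\omega_j=\sum_i\partial_i(\bar\partial_i\omega_j-\bar\partial_j\omega_i)+\bar\partial_j\operatorname{div}\omega.\tag{2.1}$$
So a compactly supported $g\in W^{1,q}$ satisfies $\nabla g=\mathcal R\mathcal L_0g$, with $\mathcal R$ a matrix of second-order Riesz transforms. Also $\mathcal L_0g=\mathcal Lg+B\nabla g$ with $|B|\le Ck$. Hence
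$$\nabla g=\sum_{j\ge0}(\mathcal RB)^j\,\mathcal R\mathcal Lg,$$
and the operator series converges on every admissible Lebesgue space. Apply this to $g=\chi u$ with cutoffs $\chi$. Finitely many uses of the Sobolev embedding give $u\in W^{1,t}_{\rm loc}$. The same formula then gives the estimate. ∎

We use Hörmander's theorem [Hö, Theorem 2.2.3] in the following form. On a box, a $\bar\partial$-closed $(0,j)$-form $g\in L^2$, $j\ge1$, equals $\bar\partial u$ for some $u$ with $\|u\|_2\le C\|g\|_2$. The constant depends only on $n$ and a bound for the diameter.

**Lemma 2.2.** *(a) Let $u\in L^1(R)$, with $\bar\partial u$ a finite measure. There is a holomorphic $h$ on $R_\delta$ with $\|u-h\|_{L^1(R_\delta)}\le C|\bar\partial u|(R)$. If $\bar\partial u\in L^P(R)$, then also $\|u-h\|_{L^\infty(R_\delta)}\le C\|\bar\partial u\|_P$.*

*(b) For a $(0,1)$-form $\omega\in W^{1,P}(R)$ there is a function $v$ with*
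$$\|v\|_{W^{1,P}(R_\delta)}\le C(\|\omega\|_P+\|\bar\partial\omega\|_P),\qquad \|\omega-\bar\partial v\|_{L^P(R_\delta)}\le C\|\bar\partial\omega\|_P.$$

*Proof.* (a) Put $u_1=T(1_R\bar\partial u)$. The kernel of $T$ is $O(|z|^{1-m})$, so $u_1$ satisfies the bounds claimed for $u-h$, on all of $R$. The function $u-u_1$ is harmonic in $R$. Convolving with a radial bump gives $|\bar\partial(u-u_1)|\le C|\bar\partial u|(R)$ on $R_{\delta/2}$. Solve $\bar\partial u_2=\bar\partial(u-u_1)$ there by Hörmander's theorem. Since $u_2$ is harmonic, its $L^2$ bound gives a uniform bound on $R_\delta$. Take $h=u-u_1-u_2$.

(b) Let $\sigma$ be the solution of $\bar\partial\sigma=\bar\partial\omega$ with least $L^2$ norm. It is orthogonal to $\bar\partial C_c^\infty$, so $\operatorname{div}\sigma=0$. By (2.1) and interior estimates for $\Delta$, we have $\|\sigma\|_{L^P(R_{\delta/2})}\le C\|\bar\partial\omega\|_P$. Now solve $\bar\partial v=\omega-\sigma$ and use interior estimates again. ∎

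By Lemmas 2.1 and 2.2(a), for each $u\in W^{1,P}(R)$ there is a holomorphic $h$ on $R_\delta$ such that
$$\|\nabla u\|_{L^P(R_\delta)}\le C(\|u\|_\infty+\|Lu\|_P),\qquad \|u-h\|_{L^\infty(R_\delta)}\le C(k\|u\|_\infty+\|Lu\|_P).\tag{2.2}$$

## 3. The commutator and the reduction of the defect

### The weak Nijenhuis tensor

The algebra $\mathcal A=H^{1/2,2}_{\rm loc}\cap L^\infty_{\rm loc}$ is closed under composition with smooth functions. For $a,b\in\mathcal A$ and a first derivative $b'$ of $b$, define
$$\langle ab',\psi\rangle=\langle b',a\psi\rangle_{H^{-1/2},H^{1/2}}.$$
This makes sense for every compactly supported $\psi\in\mathcal A$. It agrees with the pointwise product if also $b\in W^{1,1}_{\rm loc}$.

If $\psi_\epsilon$ are mollifications of $\psi$, then $a\psi_\epsilon\to a\psi$ weakly in $H^{1/2,2}$. So a distributional identity $\sum a_ib_i'=0$ may be multiplied by elements of $\mathcal A$. Mollifying both factors gives the Leibniz rule. The usual computation therefore shows that $N_J$ is $\mathcal A$-bilinear.

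We have $N_J(L_i,\bar L_j)=0$ and $N_J(L_i,L_j)=-4\sum_lN^l_{ij}(\mu)\,\pi^{1,0}\partial_l$, where $\pi^{1,0}=\frac12(I-iJ)$. The fields $\pi^{1,0}\partial_l$ form a frame of $T^{1,0}$. Thus $N_J=0$ if and only if $N(\mu)=0$. For smooth structures the same formula gives $|N(\mu)|\le C|N_J|$.

Fix a radial mollifier $\phi\ge0$ supported in the ball $B_{1/2}$, and write $a_\epsilon=a*\phi_\epsilon$. The next estimate is in the tradition of [DL] and [CET].

**Lemma 3.1.** *Let $\mu\in H^{s,p}_{\rm loc}\cap L^\infty$, with $\frac12\le s\le1$ and $1<sp<\infty$. If $N(\mu)=0$, then $N(\mu_\epsilon)\to0$ in $L^{sp}_{\rm loc}$.*

*Proof.* The entries of $N(\mu_\epsilon)=N(\mu_\epsilon)-N(\mu)_\epsilon$ are linear combinations of commutators
$$K_\epsilon=(ab')_\epsilon-a_\epsilon b'_\epsilon,$$
where $a,b$ are entries of $\mu$. By (1.1) and a cutoff, we may assume $a,b\in H^{1/2,2sp}(\mathbb R^m)$. Put
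$$[a]_B^2=\iint_{B\times B}\frac{|a(x)-a(y)|^2}{|x-y|^{m+1}}\,dx\,dy,\qquad G_\epsilon a(x)^2=\int_{|h|<2\epsilon}\frac{|a(x+h)-a(x)|^2}{|h|^{m+1}}\,dh.$$
Take $\chi\in C_c^\infty(B_1)$ equal to $1$ near $\operatorname{supp}\phi$. Then
$$K_1(0)=\big\langle\,(\chi\,(b-b_1(0)))',\ \phi\,(a-a_1(0))\,\big\rangle.$$
Duality and the fractional Poincaré inequality give $|K_1(0)|\le C[a]_{B_1}[b]_{B_1}$. Translating and rescaling,
$$|K_\epsilon(x)|\le C\epsilon^{-m}[a]_{B(x,\epsilon)}[b]_{B(x,\epsilon)}\le C\epsilon^{-m}\int_{B(x,\epsilon)}\big((G_\epsilon a)^2+(G_\epsilon b)^2\big).$$
Hence $\|K_\epsilon\|_{sp}\le C(\|G_\epsilon a\|_{2sp}^2+\|G_\epsilon b\|_{2sp}^2)$. By Stein's theorem [S1], $G_\infty a\in L^t$ whenever $a\in H^{1/2,t}$ and $2\le t<\infty$. Dominated convergence finishes the proof. ∎

**Proposition 3.2.** *Assume $(I_r)$, with $1<r\le2$ and $k\le c_n(r-1)$, and let $\overline{Q_1}\subset U$. For each $f\in W^{1,P}(Q_1)$ there is $v\in W^{1,P}(Q_{1/2})$ with*
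$$\|v\|_{W^{1,P}(Q_{1/2})}\le C\|Lf\|_{L^P(Q_1)},\qquad \|L(f-v)\|_{L^P(Q_{1/2})}\le Ck\,\|Lf\|_{L^P(Q_1)}.$$
*The constant $C$ depends only on $n$.*

*Proof.* Put $r'=r/(r-1)$, $\ell=\max(2r',P)$ and $\frac1q=\frac1r+\frac1\ell$. Then $1<q<2$ and $q^*\le2r'$. So all exponents in $[q,\ell]$ are admissible if $c_n$ is small.

Extend $\mu$ and $Lf$ by zero outside $Q_1$. Define
$$h=(I-\mu S)^{-1}Lf,\qquad v_1=Th,\qquad \omega=L(f-v_1).$$
On $Q_1$ we have $\omega=h-\bar\partial Th$, so $\operatorname{div}\omega=0$. Moreover,
$$\|v_1\|_{W^{1,P}(Q_1)}+\|\omega\|_{L^P(Q_1)}\le C\|Lf\|_P.$$
We claim that $\omega\in W^{1,P}(Q_{3/4})$ and that, on this cube,
$$\mathcal D\omega=0,\qquad \|\nabla\omega\|_{L^P(Q_{3/4})}\le C\|Lf\|_P.\tag{3.1}$$
The map $f\mapsto\omega$ is linear and bounded from $W^{1,P}$ to $L^P$. It therefore suffices to prove the claim for $f\in C^\infty(\overline{Q_1})$.

Repeat the construction with the smooth $\mu_\nu$ from $(I_r)$. This gives $h_\nu$, $g_\nu=f-Th_\nu$ and $\omega_\nu=L_\nu g_\nu$. We have $h\in L^\ell$ and
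$$h_\nu-h=(I-\mu_\nu S)^{-1}\big((\mu_\nu-\mu)(Sh-\partial f)\big)\to0\quad\text{in }L^\ell.$$
So $\partial g_\nu$ is bounded in $L^\ell(Q_1)$, and $\omega_\nu\to\omega$ in $L^\ell(Q_1)$.

The scalar equation $\operatorname{div}L_\nu g_\nu=0$ is elliptic with smooth coefficients, so $g_\nu$ is smooth in $Q_1$. We may therefore differentiate:
$$\mathcal D_\nu\omega_\nu=\big(N(\mu_\nu)\partial g_\nu,\ 0\big),\qquad \|\mathcal D_\nu\omega_\nu\|_q\le C\|N(\mu_\nu)\|_r\|\partial g_\nu\|_\ell\to0.$$
By Lemma 2.1, $\omega_\nu$ is bounded in $W^{1,q}_{\rm loc}(Q_1)$, so it converges weakly there to $\omega$. The coefficients of $\mathcal D_\nu$ converge boundedly a.e., so $\mathcal D\omega=0$. Lemma 2.1 with $t=P$ now gives (3.1), with a constant independent of $r$.

By (3.1), $|\bar\partial\omega|\le Ck|\nabla\omega|$. Hence $\|\bar\partial\omega\|_{L^P(Q_{3/4})}\le Ck\|Lf\|_P$. Let $v_2$ be the function given by Lemma 2.2(b), and put $v=v_1+v_2$. Both estimates follow, since
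$$L(f-v)=(\omega-\bar\partial v_2)+\mu\,\partial v_2.\qquad∎$$

## 4. Approximate charts

No integrability condition is assumed in this section.

An *$(\eta,e)$-chart* on a box $R$ is a map $F\in W^{1,P}(R;\mathbb C^n)$ with
$$\|F-\mathrm{id}\|_\infty\le\eta,\qquad \|LF\|_P\le e.$$
It need not be injective. We use three elementary facts.

- If $\Phi$ is holomorphic, then $|L(\Phi\circ F)|\le|\Phi'\circ F|\,|LF|$.
- If $Q(x,\rho)\subset R$, then $\rho^{-1}(F(x+\rho\,\cdot)-x)$ is an $(\eta/\rho,\rho^{-1/2}e)$-chart on $Q_1$ for $\mu(x+\rho\,\cdot)$.
- A continuous map on $\overline R$ within $\eta<\delta$ of the identity has degree $1$ over each point of $R_\delta$. In particular, its image contains $R_\delta$.

**Lemma 4.1.** *If $k,\eta,e$ are small and $R$ carries an $(\eta,e)$-chart $F$, then $R_\delta$ carries a $(C(k+e),Ce)$-chart.*

*Proof.* By (2.2) there is a holomorphic $h$ on $R_{\delta/4}$ with $|F-h|\le C(k+e)$. It is close to the identity, so $|h'-I|\le\frac12$ on $R_{\delta/2}$. Thus $h|_{R_{\delta/2}}$ has a $2$-Lipschitz inverse, whose domain contains $R_{3\delta/4}\supset F(R_\delta)$. Take $h^{-1}\circ F$. ∎

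The next lemma is a Campanato-type iteration. It shows that $F$ is nondegenerate down to scales comparable to $e$.

**Lemma 4.2.** *Let $0<\alpha\le\frac14$. There is $c=c(n,R,\delta,\alpha)>0$ with the following property. Let $F$ be an $(\eta,e)$-chart on $R$ with $k,\eta\le c$. Let $x\in R_\delta$, $0<\rho\le c$ and $e\le c\rho$. Then*
$$F(x+\rho z)=b+\rho M\tilde F(z)\qquad(z\in\overline{Q_1}),$$
*where $b\in\mathbb C^n$, $M\in GL_n(\mathbb C)$, $\|M^{-1}\|\le\rho^{-\alpha}$ and $|\tilde F-\mathrm{id}|\le\alpha$. Consequently,*
$$|F(Q(x,\rho))|\ge\rho^{3n},\qquad |F(y)-F(x)|\ge\tfrac12\rho^{1+\alpha}\quad\text{for }y\in\partial Q(x,\rho).\tag{4.1}$$

*Proof.* Let $G$ be an $(\eta_0,e')$-chart on $Q_1$, with $\eta_0\le c_1$ and $k+e'\le c_1\eta_0$. Take a holomorphic $h$ on $Q_{1/2}$ with $|G-h|\le C(k+e')$, and put $A(z)=h(0)+h'(0)z$. If $c_1$ is small, then $|h-\mathrm{id}|\le2\eta_0$. For $\theta\le\frac14$, Cauchy's estimates give
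$$\|h'(0)^{-1}\|\le1+C_1\eta_0\le2,\qquad |G-A|\le C(\theta^2+c_1)\eta_0\quad\text{on }Q_\theta.$$
Choose first $\theta$ and then $c_1$ small, depending only on $n$. Then $\theta^{-1}A^{-1}(G(\theta\,\cdot))$ is an $(\eta_0,e'/\theta)$-chart on $Q_1$ for the rescaled coefficient.

Fix $\eta_0\le\min(c_1,\theta\alpha)$ with $1+C_1\eta_0\le\theta^{-\alpha}$, and put $\rho_j=\theta^j\delta$. Start from $G_0=\delta^{-1}(F(x+\delta\,\cdot)-x)$ and iterate. As long as $\rho_j\ge\rho$ we have $e/\rho_j\le c$, so each step is allowed if $c$ is small. We obtain
$$F(x+\rho_jz)=b_j+\rho_jM_jG_j(z),\qquad \|M_j^{-1}\|\le\theta^{-j\alpha}\le\rho^{-\alpha},$$
where $G_j$ is an $(\eta_0,e/\rho_j)$-chart. For $\rho_{j+1}<\rho\le\rho_j$, take $\tilde F(z)=(\rho_j/\rho)G_j(\rho z/\rho_j)$.

Finally, $\tilde F(Q_1)\supset Q_{1/2}$, and $|\tilde F(z)-\tilde F(0)|\ge\frac12$ on $\partial Q_1$. Since $m(1+\alpha)\le3n$, this gives (4.1). ∎

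The next lemma supplies holomorphic transition maps. It is essential that the error is linear in $e$.

**Lemma 4.3.** *Let $F$ be an $(\eta,e)$-chart on $R$, with $k,\eta,e$ small. Let $u\in W^{1,P}(R)$ satisfy $|u|\le1$ and $\|Lu\|_P\le e$. Then there is a holomorphic $\Phi$ on $R_\delta$, with $|\Phi|+|\Phi'|\le C$, such that*
$$|u-\Phi\circ F|\le Ce\quad\text{on }R_{2\delta}.$$

*Proof.* By Montel's theorem it suffices to treat $e>0$. We may then assume that $F$ and $u$ are smooth on $\overline R$, by approximating them within $e$ in $W^{1,P}$. This changes only the constants. Write $R^j=R_{j\delta/4}$. By (2.2), $DF$ and $Du$ are bounded by $C$ in $L^P(R^1)$.

*Step 1: two integral bounds.* Put $\vartheta_l=dz_l+\sum_j\mu_{jl}\,d\bar z_j$. Every function $g$ satisfies
$$dg=\sum_l\partial_lg\;\vartheta_l+\sum_jL_jg\;d\bar z_j.$$
Any $n+1$ forms in the span of the $\vartheta_l$ have zero wedge product. Also, the $\vartheta$-part of $DF$ has nonnegative real determinant, because it is a complex-linear map composed with a real-linear map close to $I$. Therefore
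$$|du\wedge dF_1\wedge\dots\wedge dF_n|\le C(|Lu|+|LF|)(|Du|+|DF|)^n,$$
$$(\det DF)^-\le C|LF|\,|DF|^{m-1}.$$
Since $P\ge m$, Hölder's inequality gives
$$\int_{R^1}|du\wedge dF_1\wedge\dots\wedge dF_n|\,|DF|^{n-1}+\int_{R^1}(\det DF)^-\le Ce.\tag{4.2}$$

*Step 2: pushing $u$ forward.* For a regular value $w\in R^2$ of $F$, put
$$\hat u(w)=\sum_{x\in R^1,\ F(x)=w}u(x)\operatorname{sgn}\det DF(x).$$
By the area formula, $\|\hat u\|_{L^1(R^2)}\le C$. Let $\psi$ be a smooth $(n,n-1)$-form with compact support in $R^2$. Then $F^*\psi$ has compact support in $R^1$, and
$$\int\hat u\,\bar\partial\psi=\int\hat u\,d\psi=\int u\,d(F^*\psi)=-\int du\wedge F^*\psi.$$
The form $F^*\psi$ contains the factor $dF_1\wedge\dots\wedge dF_n$. So (4.2) gives $|\bar\partial\hat u|(R^2)\le Ce$. By Lemma 2.2(a) there is a holomorphic $\Phi$ on $R^3$ with $\|\hat u-\Phi\|_{L^1(R^3)}\le Ce$. It follows that $|\Phi|+|\Phi'|\le C$ on $R^4=R_\delta$.

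Put $v=u-\Phi\circ F$ on $R^5$. Then $|v|\le C$ and $\|Lv\|_{L^P(R^5)}\le Ce$.

Let $n_-(w)$ be the number of preimages of $w$ with negative Jacobian. By (4.2) and the area formula, $\int_{R^2}n_-\le Ce$. The degree is $1$, so $w$ has $1+2n_-(w)$ preimages. If $n_-(w)=0$, then $u$ equals $\hat u(w)$ at the only preimage. Otherwise there are at most $3n_-(w)$ preimages. Hence
$$\int_{R^5}|v|\,|\det DF|\le\int_{R^4}\big(|\hat u-\Phi|+Cn_-\big)\le Ce.\tag{4.3}$$

*Step 3: the uniform bound.* Let $d(x)$ be the sup-norm distance from $x$ to $\partial R^5$. Let $x_0$ maximize $d^{3n}|v|$ on $\overline{R^5}$. Put $\rho=d(x_0)$ and $\lambda=|v(x_0)|$. It suffices to show that $\rho^{3n}\lambda\le Ce$. Since $\rho,\lambda\le C$, we may assume $\lambda>e$ and $\rho>C_2e$, where $C_2$ is a large constant.

On $Q(x_0,\rho/2)$ we have $|v|\le2^{3n}\lambda$. Rescale (2.2) and use $W^{1,P}\subset C^{1/2}$ to get
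$$|v(x)-v(x_0)|\le C\lambda\,(|x-x_0|/\rho)^{1/2}\quad\text{on }Q(x_0,\rho/4).$$
So $|v|\ge\lambda/2$ on $Q'=Q(x_0,c_2\rho)$, for a small constant $c_2$. If $C_2$ is large, Lemma 4.2 with $\alpha=\frac14$ applies to $Q'$. Thus
$$\int_{Q'}|\det DF|\ge|F(Q')|\ge(c_2\rho)^{3n}.$$
Together with (4.3), this gives $\rho^{3n}\lambda\le Ce$. ∎

Call two boxes $A,B$ *adjacent* if they have the same intervals in all but one coordinate, and in that coordinate their intervals $(a_1,b_1)$, $(a_2,b_2)$ satisfy $a_1<a_2<b_1<b_2$. Put $W=A\cap B$. Fix a smooth cutoff $\chi$, depending only on that coordinate, that passes from $1$ to $0$ in the middle third of $(a_2,b_1)$.

The following is a special case of Forstnerič's splitting lemma [F, Theorem 4.1]. We include the short proof.

**Lemma 4.4.** *Let $\gamma:W\to\mathbb C^n$ be holomorphic, with $\epsilon=\sup|\gamma-\mathrm{id}|$ small. There are holomorphic maps $\Psi_A$ on $A_\delta$ and $\Psi_B$ on $B_\delta$, within $C\epsilon$ of the identity, such that $\Psi_B\circ\gamma=\Psi_A$ on $W_{2\delta}$.*

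*Proof.* Put $\delta_j=2^{-j-4}\delta$, $t_0=0$ and $t_{j+1}=t_j+4\delta_j$. Then $t_j<\delta/2$. Let $\gamma_0=\gamma$, and suppose that $\gamma_j=\mathrm{id}+g_j$ is defined on $W_{t_j}$. Put $\epsilon_j=\sup|g_j|$.

Solve $\bar\partial w=g_j\bar\partial\chi$ on $(A\cup B)_{t_j}$ by Hörmander's theorem. The maps $p_j=(1-\chi)g_j+w$ and $q_j=-\chi g_j+w$ are holomorphic on $A_{t_j}$ and $B_{t_j}$ respectively, and $p_j-q_j=g_j$. After shrinking these boxes by $\delta_j$, both maps and their derivatives are bounded by $\lambda_j=C\delta_j^{-n-1}\epsilon_j\ge\epsilon_j$.

If $\lambda_j\le\delta_j/4$, we can define on $W_{t_{j+1}}$
$$\gamma_{j+1}=(\mathrm{id}+q_j)\circ\gamma_j\circ(\mathrm{id}+p_j)^{-1}=\mathrm{id}+(q_j\circ\gamma_j-q_j)\circ(\mathrm{id}+p_j)^{-1}.$$
Then $\epsilon_{j+1}\le\lambda_j\epsilon_j$, so $\lambda_{j+1}\le2^{n+1}\lambda_j^2$. For small $\epsilon$, induction gives $\lambda_j\le4^{-j}\lambda_0\le\delta_j/4$ for all $j$.

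The compositions $\Psi_A^j=(\mathrm{id}+p_j)\circ\dots\circ(\mathrm{id}+p_0)$ therefore converge uniformly on $A_\delta$ and stay within $2\lambda_0$ of the identity. The same holds on $B_\delta$ for the maps $\Psi^j_B$ built from the $q_j$. On $W_{2\delta}$ we have $\Psi_B^j\circ\gamma=\gamma_{j+1}\circ\Psi_A^j$. Let $j\to\infty$. ∎

**Proposition 4.5.** *Let $k,\eta,e$ be small. If adjacent boxes $A,B$ carry $(\eta,e)$-charts $F_A,F_B$, then $(A\cup B)_\delta$ carries a $(C(k+e),Ce)$-chart.*

*Proof.* It suffices to produce the chart on $(A\cup B)_{7\delta}$ for every sufficiently small $\delta$.

Apply Lemma 4.3 on $W$ to the components of $F_B$, divided by a constant. We get a holomorphic $\gamma$ on $W_\delta$ with $|F_B-\gamma\circ F_A|\le Ce$ on $W_{2\delta}$. Since $F_A(W_{2\delta})\supset W_{3\delta}$, we have $|\gamma-\mathrm{id}|\le2\eta+Ce$ on $W_{3\delta}$.

Lemma 4.4 gives $\Psi_A$ on $A_{4\delta}$ and $\Psi_B$ on $B_{4\delta}$, with $\Psi_B\circ\gamma=\Psi_A$ on $W_{5\delta}$. Their derivatives are bounded by $2$ on $A_{5\delta}$ and $B_{5\delta}$. Hence $|\Psi_A\circ F_A-\Psi_B\circ F_B|\le Ce$ on $W_{6\delta}$. Put
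$$F=\chi\,\Psi_A\circ F_A+(1-\chi)\,\Psi_B\circ F_B.$$
Then $|LF|\le C(\chi|LF_A|+(1-\chi)|LF_B|+e)$. So $F$ is a $(C(\eta+e),Ce)$-chart on $(A\cup B)_{6\delta}$. Apply Lemma 4.1. ∎

## 5. Proofs of the positive results

### Theorem C(a)

The assertion about Sobolev coefficients is Lemma 3.1. Assume $(I_r)$, and note that it is preserved by translations and dilations.

*Existence.* Call $Q=Q(x,\rho)$ *interior* if $2Q\subset U$. Let $\mathcal E(Q)$ be the infimum of all $e$ such that $Q_1$ carries a $(\sqrt k,e)$-chart for $\mu(x+\rho\,\cdot)$. Let $\mathcal E$ be the supremum of $\mathcal E(Q)$ over all interior cubes. The identity map shows that $\mathcal E\le Ck$.

Fix $e$ with $\mathcal E<e\le\mathcal E+k$. Take any interior cube and rescale it to $Q_1$. For each $a\in\frac18\mathbb Z^m\cap[-1,1]^m$, the cube $Q(a,\frac14)$ is interior. After rescaling, it therefore carries a $(\sqrt k,e)$-chart. Apply Proposition 3.2 to each component of this chart and scale back. We obtain a $(C\sqrt k,Cke)$-chart on $Q(a,\frac18)$.

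These $17^m$ cubes have union $Q_{9/8}$. Glue their charts by Proposition 4.5, first along rows in the first coordinate, then in the second coordinate, and so on. Take $\delta=17^{-m}/32$. After each gluing, shrink all the other boxes by $\delta$ too, so that the boxes to be glued next are adjacent. The total shrinkage is less than $\frac1{32}$.

The number of steps and the boxes involved depend only on $n$. So, if $c_n$ is small,
$$Q_1\text{ carries a }(Ck,\,Cke)\text{-chart},\qquad C=C(n).\tag{5.1}$$
Decrease $c_n$ so that $Ck\le\sqrt k\le\frac12$. Taking the supremum over interior cubes gives $\mathcal E\le e/2$. Letting $e\downarrow\mathcal E$, we conclude that $\mathcal E=0$.

Now rescale the cube in the theorem to $Q_{1/2}$, so that $Q_1$ is interior. Then (5.1) holds for arbitrarily small $e$. By (2.2) and weak compactness, there is a $(Ck,0)$-chart $F$ on $Q_{3/4}$.

*Injectivity.* Fix a small $\alpha=\alpha(n)$. If $c_n$ is small, Lemma 4.2 applies at every $x\in Q_{1/2}$ and every scale $\rho\le c$. By (4.1), $F$ separates points at sup-norm distance at most $c$. It separates more distant points because $|F-\mathrm{id}|\le Ck<c/2$. By invariance of domain, $F|_{Q_{1/2}}$ is a homeomorphism onto an open set.

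*Nondegeneracy.* Each map $\tilde F$ from Lemma 4.2 is an $(\alpha,0)$-chart for the rescaled coefficient. Applying (2.2) to $\tilde F-\mathrm{id}$ gives
$$\|D\tilde F-I\|_{L^P(Q_{1/2})}\le C(\alpha+k).\tag{5.2}$$
So $DF$ is invertible on at least half of $Q(x,\rho/2)$, for every $x\in Q_{1/2}$ and every small $\rho$. By the Lebesgue density theorem, $DF$ is invertible a.e.

*Factorization.* A $W^{1,2}_{\rm loc}$ solution $u$ near $x$ lies in $W^{1,P}_{\rm loc}$, by Lemma 2.1. For small $\rho$, apply Lemma 4.3 with $e=0$ to $\tilde F$ and a multiple of $u(x+\rho\,\cdot)$. This shows that $u\circ F^{-1}$ is holomorphic near $F(x)$. The converse is the chain rule. ∎

### Theorem C(b)

Rescale $Q$ to $Q_1$. Lemma 4.2 and (5.2) apply to $F$ at each $x\in Q_{1/2}$, since neither uses $(I_r)$. Put $F_\rho=F*\phi_\rho$. At $x$, the map $M^{-1}F_\rho$ has $\partial$-derivative
$$\int\phi\,\partial\tilde F=I+O(\alpha+k).$$
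At the same point, the operator $\bar\partial-\mu(x)\partial$ sends this map to
$$\int\phi(z)\big(\mu(x+\rho z)-\mu(x)\big)\partial\tilde F(z)\,dz.$$
Hence $\partial F_\rho$ is invertible, and the smooth matrix $\mu^\rho=(\bar\partial F_\rho)(\partial F_\rho)^{-1}$ satisfies
$$|\mu^\rho(x)-\mu(x)|\le C\|\mu(x+\rho\,\cdot)-\mu(x)\|_{L^2(Q_1)}.$$
So $|\mu^\rho|\le Ck$, and $\mu^\rho\to\mu$ a.e. The map $F_\rho$ solves the system with coefficient $\mu^\rho$. Thus $N(\mu^\rho)\partial F_\rho=0$, and so $N(\mu^\rho)=0$. ∎

### Theorem A and Corollary D

At any point, choose smooth coordinates in which $J$ is standard at that point. By continuity, $k$ is as small as we like on a small neighbourhood. There $(I_r)$ holds for some fixed $r\in(1,2]$, by Lemma 3.1 or by hypothesis. Theorem C(a) gives charts with holomorphic transition maps, and it identifies their holomorphic functions.

Since $k$ can be made arbitrarily small, Lemma 2.1 gives $W^{1,t}_{\rm loc}$ regularity for every $t<\infty$. Likewise, (4.1) holds with arbitrarily small $\alpha$ for a chart on a small enough neighbourhood. Any other chart differs from it by a biholomorphism. This gives the Hölder continuity of the inverses.

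It remains to prove the $H^{1+s,q}$ regularity in Theorem A. Here we follow [P, Section 3] directly. Let $1<q<p$ and $\frac1\ell=\frac1q-\frac1p$. Work on a neighbourhood where $q$ and $\ell$ are admissible. Let $Lf=0$, and let $\chi$ be a cutoff. Cut $\mu$ off away from $\operatorname{supp}\chi$. Then $h=\bar\partial(\chi f)$ satisfies
$$(I-\mu S)h=\psi,\qquad \psi=fL\chi\in H^{s,p}\cap L^\infty.$$
Since $\psi$ has compact support, it lies in $H^{s,q}$ [P, Lemma 2.2].

The functions $h^\epsilon=(I-\mu_\epsilon S)^{-1}\psi_\epsilon$ converge to $h$ in $L^q\cap L^\ell$. Difference quotients show that they lie in $W^{1,q}$. For $s<1$, put $D^s=(-\Delta)^{s/2}$. We use the Kato–Ponce type estimate
$$\|D^s(ab)-aD^sb\|_q\le C_{s,p,q}\|D^sa\|_p\|b\|_\ell\qquad(a\in C_c^\infty);$$
see [Hof, Corollary 1.2] and [P, Theorem 3.3]. For $s=1$ it holds with $D^s=\nabla$, by the Leibniz rule. Now
$$(I-\mu_\epsilon S)D^sh^\epsilon=[D^s,\mu_\epsilon]Sh^\epsilon+D^s\psi_\epsilon,$$
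and the right side is bounded in $L^q$. So $h\in H^{s,q}$. Since $\partial(\chi f)=Sh$, we get $\chi f\in H^{1+s,q}$. ∎

## 6. The counterexamples

We construct a quasiconformal map that sends a Cantor set of zero length to one that is not removable for bounded holomorphic functions. This use of nested radial stretchings is classical; compare [A]. We then insert a non-removable function into the second Cauchy–Riemann equation.

Fix a small $\tau>0$. For Theorem B take $t_j=\tau/\sqrt j$. For Theorem C(c) take $t_j=\tau$. Put
$$T_j=t_1+\dots+t_j,\qquad r_j=4^{-j}e^{-T_j},\qquad \rho_j=4^{-j}e^{T_j},$$
with $T_0=0$. In both cases $\sum_je^{-T_j}<\infty$.

### The planar map

Let $c$ range over the four points $\frac25(\pm1\pm i)$. The closed discs $\overline D(c,\frac38)$ are disjoint and lie in the open unit disc $\mathbb D$. Fix a smooth function $\psi$ equal to $1$ on $[0,0.3]$ and to $0$ on $[0.35,\infty)$. Define
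$$f_t(z)=c+(z-c)e^{2t\psi(|z-c|)}\quad\text{on }D(c,\tfrac38),$$
and $f_t(z)=z$ elsewhere. For $0<t\le\tau$ this is a diffeomorphism with $\|f_t-\mathrm{id}\|_{C^2}\le Ct$. It maps $D(c,e^{-t}/4)$ onto $D(c,e^t/4)$ by a homothety.

To each word $(c_1,\dots,c_j)$ attach two closed discs of generation $j$:

- a source disc, with centre $x=\sum_ir_{i-1}c_i$ and radius $r_j$;
- a target disc, with centre $y=\sum_i\rho_{i-1}c_i$ and radius $\rho_j$.

Let $E$ and $E'$ be the limiting Cantor sets of the source and target discs. The projection of either set to a coordinate axis is covered by $2^j$ intervals of length $2\rho_j$. So almost every line parallel to an axis misses $E$ and $E'$.

Define $\varphi=\mathrm{id}$ outside $\mathbb D$. On a source disc of generation $j$ with its four children removed, put
$$\varphi(x+r_jz)=y+\rho_jf_{t_{j+1}}(z).$$
Neighbouring formulas agree near their common boundary circles. So $\varphi$ is a diffeomorphism from $\mathbb C\setminus E$ onto $\mathbb C\setminus E'$. It extends to a homeomorphism of $\mathbb C$, because corresponding nested discs shrink to points.

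Let $A_j$ be the union of these pieces of generation $j$, and put $d=\operatorname{dist}(\cdot,E)$. On $A_j$,
$$d\asymp r_j,\qquad \operatorname{dist}(\varphi,E')\asymp\rho_j,\qquad |\partial\varphi|\asymp\rho_j/r_j,\qquad |\nabla^2\varphi|\le C\rho_j/r_j^2.\tag{6.1}$$

### The structure

Let $\sigma$ be the probability measure on $E'$ that gives each target disc of generation $j$ the mass $4^{-j}$. Any disc of radius $\rho_j$ has mass at most $9\cdot4^{-j}$. Hence
$$\sup_\zeta\int\frac{d\sigma(\xi)}{|\zeta-\xi|}\le1+9\sum_{j\ge0}\frac{4^{-j}}{\rho_{j+1}}\le C\sum_{j\ge0} e^{-T_j}<\infty.$$
For small $\epsilon>0$, the function
$$G(\zeta)=\tau+\epsilon\int\frac{d\sigma(\xi)}{\zeta-\xi}$$
therefore satisfies $\tau/2\le|G|\le2\tau$. It is holomorphic off $E'$, and $\bar\partial G=\pi\epsilon\sigma$.

Off $E$, put
$$\beta=\frac{\bar\partial\varphi}{\partial\varphi},\qquad a=\frac{G\circ\varphi}{\partial\varphi},$$
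and put $\beta=a=0$ on $E$. Define $\mu$, and hence $J$, by
$$L_1=\bar\partial_1-\beta(z_1)\partial_1,\qquad L_2=\bar\partial_2-a(z_1)\partial_1,\qquad L_j=\bar\partial_j\quad(j\ge3).$$
By the bound on $f_t$, (6.1) and Cauchy's estimate for $G'$, we have on $A_j$
$$|\beta|\le Ct_{j+1},\qquad |a|\le C\tau e^{-2T_j},\qquad |\nabla\beta|+|\nabla a|\le C/r_j.$$
Outside $\mathbb D$ we have $\beta=0$ and $a=G$. Thus $|\mu|\le C\tau$, and $|\nabla\mu|+|\nabla J|\le C/d(z_1)$ off $\Sigma=E\times\mathbb C^{n-1}$. If $t_j\to0$, then $J$ is continuous.

### Regularity

Almost every line parallel to a real coordinate axis misses $\Sigma$. So $\mu,J\in W^{1,p}_{\rm loc}$ as soon as $d^{-p}$ is locally integrable. We have
$$\int_{\mathbb D}d^{-p}\le C\sum_j4^jr_j^{2-p}=C\sum_j4^{j(p-1)}e^{-(2-p)T_j}.$$
This is finite for $p=1$ in both cases. When $t_j=\tau$ and $\tau$ is small, it is also finite for $p=1+\tau/2$, since $\log4<2$. This gives the regularity and size claimed in Theorem C(c), with $r=1+\tau/2$.

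Now let $\frac12\le s<1$ and $p=1/s\in(1,2]$. The gradient bound gives $|J(z+h)-J(z)|\le C\min(1,|h|/d(z_1))$. Therefore
$$\int_{\mathbb R^m}\frac{|J(z+h)-J(z)|^p}{|h|^{m+1}}\,dh\le\frac{C_p}{d(z_1)}\in L^1_{\rm loc}.$$
So $J$ is locally in the Besov space $B^s_{p,p}$, which is contained in $H^{s,p}$ for $1<p\le2$ [S2, Chapter V].

### Formal integrability

Off $\Sigma$, replace $z_1$ by the coordinate $\zeta=\varphi(z_1)$. We have $L_1\zeta=0$ and $L_2\zeta=-G(\zeta)$. So the $L_j$ span the same bundle as
$$\partial_{\bar\zeta},\qquad \bar\partial_2-G(\zeta)\partial_\zeta,\qquad \bar\partial_3,\ \dots,\ \bar\partial_n.$$
These fields commute, so $N_J=0$ off $\Sigma$. Since $J\in W^{1,1}_{\rm loc}$, the tensor $N_J$ is a locally integrable function. As $\Sigma$ is a null set, $N_J=0$ as a distribution.

### Absence of charts

Let $u$ be continuous near a point of $\Sigma$ and $J$-holomorphic off $\Sigma$. By ellipticity, $u$ is smooth off $\Sigma$. Write it as a function of $(\zeta,z')$, where $z'=(z_2,\dots,z_n)$, on a polydisc $D\times D'$ with $D$ centred at a point of $E'$.

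Let $v$ be a mollification of $u$ in $z'$ alone. Then $v$ and all its $z'$-derivatives are continuous, and
$$\partial_{\bar\zeta}v=0,\qquad \bar\partial_2v=G\,\partial_\zeta v\qquad(\zeta\notin E').$$

Fix $z'$. Since $|G|\ge\tau/2$, the gradient of $v(\cdot,z')$ is bounded on $K\setminus E'$ for every compact $K\subset D$. Almost every line parallel to an axis misses $E'$, so $v(\cdot,z')\in W^{1,\infty}_{\rm loc}(D)$. By Weyl's lemma, it is holomorphic in all of $D$. So is $\bar\partial_2v(\cdot,z')$, as a locally uniform limit of combinations of difference quotients.

Suppose that $\partial_\zeta v(\cdot,z')\not\equiv0$. Then $G$ agrees a.e. on $D$ with the meromorphic function $\bar\partial_2v/\partial_\zeta v$. This function is bounded, hence holomorphic. That contradicts $\bar\partial G=\pi\epsilon\sigma$, because $\sigma(D)>0$.

Thus $v$ is independent of $\zeta$. Letting the mollification parameter tend to zero, so is $u$. This proves Theorem B and Theorem C(c). ∎
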